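\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Int{\operatorname{Int}}
\def\Fr{\operatorname{Fr}}
\def\bord{\partial}
\def\Rr{\mathbf{R}}
\def\Zz{\mathbf{Z}}
\def\calA{\mathcal{A}}
\def\calG{\mathcal{G}}
\def\calT{\mathcal{T}}

\newtheorem*{main}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\begin{document}
\title{Nonpositive curvature on end-irreducible open $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every orientable, irreducible, end-irreducible open $3$-manifold carries a complete Riemannian metric of nonpositive sectional curvature.
\end{abstract}

\section*{Introduction}

Nonpositive curvature is well understood on $3$-manifolds of finite topological type. Building on Thurston's hyperbolization theorem, B.~Leeb~\cite{leeb} showed that a closed Haken manifold has a metric of sectional curvature $K\le 0$ unless it is a graph manifold, and that some closed graph manifolds have none. His method also gives a complete metric with $K\le0$ on the interior of any compact aspherical $3$-manifold with nonempty boundary~\cite[Theorem~2.3]{bel}.

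Much less is known when the fundamental group is infinitely generated. In that setting the natural counterparts of Haken manifolds are the irreducible open manifolds which are \emph{end-irreducible}. This means that they are exhausted by compact connected submanifolds $M_k\subset\Int M_{k+1}$ whose boundaries are incompressible. Equivalently, they are obtained by gluing infinitely many compact irreducible manifolds with incompressible boundary, along arbitrary diffeomorphisms of boundary components. We show that Leeb's theorem holds for this whole class, and that there are no exceptions.

\begin{main}
Let $M$ be a connected, orientable, irreducible, end-irreducible open $3$-manifold. Then $M$ has a complete smooth Riemannian metric with $K\le0$.
\end{main}

Infinite graph manifolds were studied by Buyalo and Kobel'skii~\cite{bk}, and hyperbolic metrics on certain infinite gluings were constructed in~\cite{ss,bmns}. The closest work is that of T.~Cremaschi~\cite{cre}, who assumes that the $M_k$ are hyperbolizable. He constructs a characteristic submanifold for such $M$. When the components of $\bord M_k$ have uniformly bounded genus, he determines whether $M$ is hyperbolic, and he sketches how to derive singular locally CAT(0) metrics from that theorem~\cite[Remark~4.24]{cre}. Our metrics are smooth, essential tori are allowed, and the genus may grow at any rate. One cannot hope for constant curvature, even in the absence of tori~\cite{cre2}.

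Here is an outline of the proof. We first split $M$ along a locally finite family of tori and open annuli. The need for open annuli was pointed out by Maillot~\cite{mai}, who also showed that general irreducible open manifolds have no locally finite splitting of JSJ type. We then cut the noncompact pieces which are not Seifert fibered into \emph{stages}. A stage may be noncompact, but its ends have bounded complexity, so that it can be geometrized by a limiting argument of the kind used in~\cite{ss,cre}. Consecutive stages induce unrelated metrics on their common frontier. We reconcile them by inserting a long cone of very small slope, so each stage is much larger than the previous one. Meanwhile the open annuli have to remain flat, with constant circumference. For this we collapse them to singular lines, and open them up again afterwards.

All $3$-manifolds below are orientable. Unless it is called open or singular, an \emph{annulus} is compact, embedded and $\pi_1$-injective, and its boundary curves are its \emph{ends}. A loop in a surface is \emph{peripheral} if it is homotopic into the boundary. We write $\Fr$ for the frontier and $\Pi$ for the pair of pants.

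We use Kneser--Haken finiteness and Waldhausen's theorems on homotopic incompressible surfaces and homeomorphisms~\cite{jaco,wal}. We also use the \emph{enclosing theorem}~\cite{js,joh}: if $X$ is compact and irreducible and $F\subset\bord X$ is a compact incompressible surface, then all essential singular annuli of $(X,F)$ can be homotoped into one compact submanifold, whose components are $I$-bundles meeting $F$ in their horizontal boundary and Seifert manifolds meeting $F$ in fibered subsurfaces.

\section{Annuli and tori}

Let $M'$ be $M$ cut along the toral components of all the $\bord M_k$. Let $S_k$ be the union of the other components of $\bord M_k$, and let $S=\bigcup S_k$. The components of $M'$ cut along $S$ are called \emph{layers}.

Define a graph $\calG$ as follows. Its vertices are the isotopy classes of nontrivial simple closed curves in $S$, and two of them are adjacent if they cobound an annulus in a layer. By the enclosing theorem, $\calG$ is locally finite. A set of vertices represented by disjoint curves is \emph{escaping} if all components of the subgraph it spans are infinite. By Zorn's lemma there is a maximal escaping set $C$, possibly empty. Let $\nu C$ be a regular neighborhood of $C$ in $S$.

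In each layer, choose a maximal family of disjoint annuli with ends in $\nu C$, such that none is parallel into $\nu C$ and no two are parallel through annuli with ends in $\nu C$. This family is finite. Let $V$ be a regular neighborhood of the union of $\nu C$ and all these annuli, to which we add the complementary components that are solid tori contained in a layer. Then $V$ is a closed subset of $M$. It is Seifert fibered, with the curves of $C$ as fibers. From now on a \emph{fiber} means a fiber lying in $\bord V$.

Let $W$ be the closure of $M'\setminus V$, and let $Y=S\cap W$. All components of $Y$ have negative Euler characteristic.

\begin{prop}\label{annuli}
\begin{enumerate}
\item[(i)] The components of $V$ are noncompact. Those of $\bord V$ are incompressible tori and open annuli.
\item[(ii)] Let $A\subset W$ be an annulus meeting $Y$ in nontrivial circles. If one of them is peripheral in $Y$, or if an end of $A$ is a fiber, then all of them are peripheral in $Y$.
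\item[(iii)] An annulus in $W$ whose two ends are fibers is parallel into $\bord V$.
\item[(iv)] For each $k$ there is $m>k$ such that, if an annulus in $W$ meets $Y$ in nontrivial circles and meets both $S_k$ and $S_m$, then these circles are peripheral in $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Cut a layer along its chosen family. By maximality, an annulus in the result whose ends are cores of $\nu C$ or of chosen annuli is parallel into the union of $\nu C$ and the chosen annuli. This proves (iii) for annuli contained in a layer. It also shows that two curves of $C$ which are adjacent in $\calG$ lie in the same component of $V$.

(i) Since $C$ is escaping, the components of $V$ are noncompact. A fiber is nontrivial in $\pi_1M$, so a compressible component of $\bord V$ would be a torus bounding a solid torus. This solid torus contains no component of $V$ or $Y$, and no incompressible torus. Hence it is a complementary component inside a layer, and has been added to $V$, a contradiction.

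(ii) The circles of $A\cap Y$ are disjoint from each other and from $C$, and they are joined to $C$ by a path in $\calG$ passing only through them. Adding them to $C$ gives an escaping set. So they are isotopic to curves of $C$.

(iii) We remove trivial circles from $A\cap Y$ and induct on the number of remaining ones. By (ii) they are peripheral. Surgery along the collar of $\bord Y$ cut off by an outermost one gives two annuli whose ends are fibers and which have fewer circles. Their spanning arcs are homotopic into $\bord V$, hence so is that of $A$. Thus $A$ is parallel into $\bord V$.

(iv) Let $\Omega_m$ be the set of nonperipheral simple curves of $Y\cap S_k$ which are joined to $S_m$ by an annulus in $W\cap(M_m\setminus\Int M_k)$. If (iv) fails, then by (ii) no $\Omega_m$ is empty. These sets decrease with $m$. By the enclosing theorem, each consists of all nonperipheral simple curves isotopic into some incompressible subsurface. Hence they stabilize, and some curve $c$ belongs to all of them.

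The corresponding annuli give arbitrarily long simple paths in $\calG$ which start at $c$ and consist of curves disjoint from each other and from $C$. By K\"onig's lemma there is an infinite such path. Adding it to $C$ contradicts maximality.
\end{proof}

\begin{prop}\label{tori}
There is a locally finite family $\calT$ of disjoint incompressible tori in $W$, meeting $Y$ only in nontrivial nonperipheral circles, such that each component $Q$ of $W$ cut along $\calT$ has the following properties.
\begin{enumerate}
\item[(i)] Every incompressible torus in $Q$ is boundary parallel.
\item[(ii)] If $Q$ is noncompact, every properly embedded annulus in $Q$ is boundary parallel.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $T\subset W$ be an essential torus meeting $Y$ in nontrivial circles. Suppose that one of them is peripheral. Surgery along an outermost collar turns $T$ into an annulus whose ends are fibers. By Proposition~\ref{annuli}(iii), $T$ is homotopic into $\bord V$, which is impossible. So no circle is peripheral. By Proposition~\ref{annuli}(iv), if $T$ meets $M_k$ then it lies in $M_m$.

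Choose inductively maximal families $\calT_k\supset\calT_{k-1}$ of disjoint, pairwise nonparallel such tori in $M_k$. By the above and Kneser--Haken finiteness, their union $\calT$ is locally finite. It satisfies (i) by maximality.

(ii) If both ends are fibers, apply Proposition~\ref{annuli}(iii). An essential annulus with both ends on boundary tori would make $Q$ a compact Seifert manifold, by (i). If an annulus $A$ joined a boundary torus $T$ to an open annulus of $\bord Q$, then the frontier of a regular neighborhood of $A\cup T$ would contradict Proposition~\ref{annuli}(iii).
\end{proof}

By Thurston's hyperbolization theorem~\cite{kap}, each compact $Q$ is Seifert fibered or has hyperbolic interior of finite volume. The next three sections deal with the others.

\section{Thin submanifolds}

Fix a noncompact $Q$. A compact properly embedded surface in $Q$ is \emph{admissible} if its boundary consists of fibers. It is \emph{clean} if in addition its components are incompressible with $\chi<0$, and every loop in it which is homotopic in $Q$ to a nontrivial power of a fiber is peripheral.

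Annular components of $Y\cap Q$ have their ends on $\calT$ and are boundary parallel. As $Q$ is noncompact, some component of $Y\cap Q$ must have $\chi<0$. The components $Q_k$ of $Q\cap M_k$ which contain it exhaust $Q$, and carry nonabelian subgroups of $\pi_1Q$.

Suppose that a compact neighborhood of $Q_k$ has admissible frontier. We can \emph{tidy} it as follows. We keep only the component containing $Q_k$. By irreducibility and Proposition~\ref{tori}, each frontier component with $\chi\ge0$ cuts off a compact region carrying an abelian subgroup of $\pi_1Q$. This region does not contain $Q_k$, and we add it.

Among compact connected neighborhoods $N$ of $Q_k$ whose frontier is admissible and has only components with $\chi<0$, call \emph{optimal} those which minimize $-\chi(\Fr N)$ and, subject to this, maximize the number of boundary curves of $\Fr N$.

\begin{lem}\label{optimal}
If $N$ is optimal, then $\Fr N$ is clean and $Q\setminus\Int N$ has no compact component.
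\end{lem}

\begin{proof}
Adding a compact complementary component would decrease $-\chi(\Fr N)$. A compressing disk for $\Fr N$ can be chosen disjoint from $Q_k$, because $\Fr Q_k$ is incompressible. Compressing and tidying would again decrease $-\chi(\Fr N)$.

Suppose that a nonperipheral loop of $\Fr N$ is homotopic to a power of a fiber. Cut the homotopy along $\Fr N$ and apply the enclosing theorem. This gives an annulus $A$, with interior disjoint from $\Fr N$, which joins a nonperipheral curve $\alpha\subset\Fr N$ to a fiber.

We can make $A$ miss $Q_k$. Indeed, remove the trivial circles of $A\cap\Fr Q_k$. If a circle remains, let $\beta$ be the first one after $\alpha$. By Proposition~\ref{annuli}(ii), $\beta$ cuts off a collar of $\bord Y$. This collar misses $\calT$, so it lies in $\Fr Q_k$. We substitute it for the part of $A$ beyond $\beta$ and push off $Q_k$. Now surgery along $A$, followed by tidying, either decreases $-\chi(\Fr N)$, or preserves it and creates two more boundary curves. This is a contradiction.
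\end{proof}

Hence $Q$ has an exhaustion $L_1\subset L_2\subset\cdots$ by optimal submanifolds. By Proposition~\ref{annuli}(iv), after passing to a subsequence:
\begin{quote}
(D) An annulus with one end in $L_i$ and the other outside $\Int L_{i+1}$ is homotopic in $Q$ to a fiber.
\end{quote}

Let $N$ be a connected $3$-submanifold which is a closed subset of $Q$ and has clean frontier. We say that $N$ is \emph{thin} if it is compact, or if it is exhausted by compact submanifolds with clean frontiers of bounded Euler characteristic and has no end of the form $\Pi\times[0,\infty)$.

\begin{prop}\label{thin}
Every compact subset of $Q$ has a thin neighborhood $N$ such that:
\begin{enumerate}
\item[(i)] $Q\setminus\Int N$ has no compact component;
\item[(ii)] every annulus in $Q\setminus\Int N$ whose ends are nonperipheral curves of $\Fr N$ is parallel into $\Fr N$.
\end{enumerate}
\end{prop}

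\begin{proof}
Take an optimal neighborhood of a large $Q_k$, and let $-c$ be the Euler characteristic of its frontier. We may assume that it lies in $\Int L_1$. If an annulus in $\Int L_m$ violates (ii), add a regular neighborhood of it and tidy. The result is still optimal and still lies in $\Int L_m$, and the region between the old and new frontiers is not a product. By Kneser--Haken finiteness in the double of $L_m$ along $L_m\cap\bord Q$, this process stops. We get an optimal $N_m\subset\Int L_m$ which satisfies (ii) for annuli in $\Int L_m$.

Isotope $F_m=\Fr N_m$ in $L_m\setminus Q_k$ so that it meets $\bigcup\Fr L_i$ in a minimal number of circles. No circle is trivial. No circle is peripheral in $\Fr L_i$ either. Otherwise take an outermost one. It is peripheral in $F_m$ too, since $F_m$ is clean. The two collars that it cuts off form a boundary parallel annulus, and we can reduce the intersection.

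By (D), every piece of $F_m$ running from $\Fr L_i$ to $\Fr L_{i+1}$ now has $\chi<0$. Hence each of the at most $c$ components of $F_m$ meets at most $c+1$ of the surfaces $\Fr L_i$. After passing to a subsequence, we have $F_m=F_m'\sqcup F_m''$, where $F'_m$ lies in the interior of a fixed $L_a$ and $F''_m$ leaves every compact set.

For large $m$, the frontier of each component of $Q\setminus\Int L_a$ is therefore either contained in $N_m$ or disjoint from it. Let $E$ be the union of the components of the first kind. We may assume that $E$ is independent of $m$. Fix a large $n>a+1$ in our subsequence, and set
\[
N=(N_n\cap L_a)\cup E .
\]
Then $N\supset N_n$ and $\Fr N=F'_n$, and (i) holds. The compact submanifolds $(N_n\cap L_a)\cup(N_m\cap E)$ exhaust $N$. Their frontiers $F'_n\sqcup F''_m$ are clean, with $\chi\ge-2c$. An annulus as in (ii) is not homotopic to a fiber, so by (D) it can be isotoped into $\Int L_{a+1}$. Thus (ii) follows from the choice of $N_n$.

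Finally, $N$ has finitely many ends. We cut off small neighborhoods of those of the form $\Pi\times[0,\infty)$. This preserves (i) and (ii), since all simple curves in $\Pi$ are peripheral.
\end{proof}

Applying this repeatedly and taking unions, we exhaust $Q$ by a finite or infinite sequence $\emptyset=N^0\subset N^1\subset N^2\subset\cdots$ of such submanifolds. We arrange that for each $i$ there is $a$ with $\Fr N^i\subset L_a$ and $L_{a+1}\subset\Int N^{i+1}$. A component $X$ of $N^{i+1}\setminus\Int N^i$ is called a \emph{stage}. It is thin. The components of $\Fr X$ are its \emph{faces}. They are \emph{inner} if they lie in $N^i$, and \emph{outer} otherwise.

\begin{prop}\label{blocks}
A stage $X$ can be cut along a finite family $\calA$ of annuli, whose ends are nonperipheral curves on outer faces, into \emph{blocks} $Z$ of the following types. Here the faces of $Z$ are the pieces of faces of $X$ that it contains, and $\Phi$ is their union.
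\begin{enumerate}
\item[(a)] $Z$ is a solid torus or $T^2\times I$, and its faces are annuli.
\item[(b)] $(Z,\Phi)=(\Pi\times I,\Pi\times\bord I)$, with at most one inner face.
\item[(c)] $Z$ is \emph{acylindrical}: its faces have $\chi<0$, it is not a product $\Pi\times I$, and every properly embedded annulus disjoint from $\bord\Phi$ is boundary parallel.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A$ be a properly embedded annulus in $X$, disjoint from the boundaries of the faces, with one end nonperipheral on an inner face. By cleanness and (D), the other end is not a fiber, is not peripheral in a face, and does not lie on an outer face. If it lay on a torus $T\subset\bord X$, the frontier of a regular neighborhood of $A\cup T$ would contradict Proposition~\ref{thin}(ii). So by the same proposition $A$ is parallel into the inner face.

Let $\calA$ be a maximal family of disjoint annuli with nonperipheral ends on outer faces, pairwise nonparallel and not parallel into a face. By (D) they can be isotoped into a fixed $L_i$, so $\calA$ is finite.

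Suppose that a block $Z$ has an annular face. Consider the union of its annular faces and of the copies of members of $\calA$ in $\bord Z$, and let $R$ be the component containing that face. If $R$ were an annulus, maximality applied to a parallel copy of $R$ would make $Z$ a solid torus, although $R$ abuts on a face with $\chi<0$. So $R$ is a torus. By Proposition~\ref{tori}(i) it cuts off a solid torus or $T^2\times I$ from $Q$. This region cannot contain a face of $X$, so it is $Z$.

Now suppose that $Z$ has no annular face, and let $A\subset Z$ be an annulus as in (c). We slide its ends off the copies of $\calA$. If no end is nonperipheral in a face of $X$, then $A$ is boundary parallel by Proposition~\ref{tori}(ii). If both are, it is boundary parallel by the first paragraph or by maximality. By cleanness, the only other possibility is that $A$ joins an outer face to a torus $T$. Maximality, applied to the frontier of a neighborhood of $A\cup T$, then gives $Z=T^2\times I$, which is excluded.

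Lastly, a block $\Pi\times I$ cannot have two inner faces, by Proposition~\ref{thin}(i).
\end{proof}

\section{Hyperbolic blocks}

Let $Z$ be an acylindrical block, and let $P$ be the closure of $\bord Z\setminus\Phi$. The components of $P$ are tori, and products of $S^1$ with intervals which need not be compact. The next statement is a variant, with prescribed cusps and geodesic boundary, of the acylindrical case of Cremaschi's theorem~\cite{cre}.

\begin{prop}\label{hyp}
There is a complete hyperbolic manifold with totally geodesic boundary from which $Z$ is obtained by removing open cusp neighborhoods, in such a way that $\Phi$ is the geodesic part of $\bord Z$ and $P$ is the horospherical part.
\end{prop}

\begin{proof}
If $Z$ is compact, its double along $\Phi$ is Haken, atoroidal and not Seifert fibered. The result then follows from Thurston's theorem and Mostow rigidity~\cite{kap}.

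Otherwise, exhaust $Z$ by compact connected submanifolds $Z_j$ which contain $\Phi$ and the copies of $\calA$, and whose frontiers $G_j$ in $Z$ are clean, with bounded $\chi$. Call the components of $Z_{j+1}\setminus\Int Z_j$ \emph{shells}. By thinness and (D), we may assume that no shell is $\Pi\times I$, and that every annulus running across a shell from $G_j$ to $G_{j+1}$ has peripheral ends.

The same is then true of singular annuli. Indeed, by the enclosing theorem a counterexample would lie in a product $\Pi\times I$ with peripheral vertical boundary, and this product would fill the shell by Proposition~\ref{tori}(ii). Consider the Bass--Serre tree of the splitting of $\pi_1Z$ along $\bigcup G_j$. We have shown:
\begin{quote}
$(*)$ A path in this tree which runs across a shell has abelian stabilizer.
\end{quote}

Cut $Z_m$ along a maximal family of annuli with nonperipheral ends on $G_m$, as in Proposition~\ref{blocks}. These annuli can be chosen disjoint from $Z_{m-1}$. For $m\ge3$ the piece containing $Z_{m-1}$ is compact and acylindrical. Let $\rho_m$ be the holonomy of its hyperbolic structure.

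Thurston's compactness theorem says the following. For a pared manifold with incompressible boundary, the discrete faithful representations which are parabolic on the pared locus are bounded, up to conjugacy, on each component of the complement of the window. (This is the first part of~\cite[Theorem~0.1]{th3}; see also~\cite[Theorem~2.7]{bbcm}. The second part, corrected in~\cite{ohs}, is not used.) The window of $(Z_{j+1},P\cap Z_{j+1})$ can be isotoped off $Z_j$, apart from collars of $P$. So after conjugation a diagonal subsequence of $(\rho_m)$ converges on every $\pi_1Z_j$. The limit $\rho$ is a discrete faithful representation of $\pi_1Z$, by the theorems of Chuckrow and J{\o}rgensen~\cite{kap}.

The groups of the components of $P$ remain maximal parabolic subgroups. The groups of the faces remain Fuchsian, and the open half-spaces that they bound remain disjoint. Let $H$ be $\mathbf H^3/\rho(\pi_1Z)$ minus the corresponding open funnels and small open cusp neighborhoods. We have to show that $H$ is diffeomorphic to $Z$.

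\paragraph{Claim} There are maps $f_j:(G_j,\bord G_j)\to(H,\bord H)$, in the homotopy classes given by $\rho$, whose images leave every compact set.

\medskip
Let $\sigma_j$ be a pleated surface of finite area in $\mathbf H^3/\rho(\pi_1Z)$ representing $\Int G_j$. It misses the funnels. As $\chi(G_j)$ is bounded, each point where the surface has injectivity radius at least $\epsilon$ is the base point of two noncommuting loops of length at most $D(\epsilon)$. If $\sigma_j$ met a fixed compact set for infinitely many $j$, discreteness would give a nonabelian subgroup conjugate into the groups of two different $G_j$'s. This contradicts $(*)$.

For the same reason, if the cusp neighborhoods were chosen small enough, $\sigma_j$ maps the thick part of the surface into $H$. A thin annulus of the surface can enter only toral cusps of $P$, by cleanness and the above property of singular annuli. We project it vertically to the boundary tori. We replace each cusp of the surface by the vertical annulus joining its boundary to $\bord H$. This annulus has bounded height. The resulting maps $f_j$ prove the Claim.

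\medskip
Fix $j$. For $n>j$ let $p:H_n\to H$ be the cover corresponding to $\pi_1Z_n$. A compact core of $H_n$ relative to the cusps of $P\cap Z_n$~\cite{mcc} is a pared manifold homotopy equivalent to $(Z_n,P\cap Z_n)$. By Johannson's theorem~\cite{joh,cm}, such an equivalence is homotopic to a homeomorphism outside the characteristic submanifolds. Hence $Z_j$ embeds in $H_n$ in the right homotopy class, with $P\cap Z_j$ going to the horospherical boundary. By Waldhausen's theorem we can send $\Phi$ to the geodesic boundary. Call the image $Z_j^*$.

For large $n$, a small neighborhood of $f_j(G_j)$ lifts homeomorphically to $H_n$. We use a standard consequence of the least area theory of~\cite{fhs}: a two-sided incompressible surface which is properly homotopic into an open set is isotopic into it (cf.~\cite{cmin}). So we may assume that $\Fr Z_j^*$ lies in the lifted neighborhood, where $p$ is injective.

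If another component of $p^{-1}(p(\Fr Z_j^*))$ met $Z_j^*$, it would lie in $Z_j^*$ and be compact. Then $\pi_1Z_j\cap g\pi_1Z_jg^{-1}$ would be nonabelian for some $g\notin\pi_1Z_n$, contradicting $(*)$. So $p$ maps $Z_j^*\setminus\Fr Z_j^*$ properly onto a component of $H\setminus p(\Fr Z_j^*)$. The degree is one near the frontier. Hence $Z_j^*$ embeds in $H$.

Let $\Lambda\subset H$ be a compact connected set carrying $\pi_1Z_1$. For large $j$ it misses $\Fr Z_j^*$, by the Claim. It cannot lie outside $Z_j^*$, for then $\pi_1Z_1$ would be conjugate into the group of a component of $G_j$, against $(*)$. So a subsequence of the $Z_j^*$ exhausts $H$. By $(*)$ again, each inclusion $Z_j^*\subset Z_{j'}^*$ induces the same outer homomorphism as $Z_j\subset Z_{j'}$. By Waldhausen's theorems the two inclusions are isotopic. Hence $H\cong Z$.
\end{proof}

\section{A change of scale}

By the Margulis lemma, applied to doubles along $\Phi$, there is a universal $\mu>0$ such that the cusps in Proposition~\ref{hyp} have disjoint standard neighborhoods on whose frontiers the shortest closed Euclidean geodesic has length $\mu$. Set $\delta=\mu/4$. Fix a smooth convex nondecreasing function $\varphi$ with $\varphi=1$ on $[0,1/2]$ and $\varphi(x)=x$ for $x\ge2$. The coordinate $\theta$ runs over $\Rr/\Zz$.

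A \emph{cone metric} on a compact surface $F$ is a metric with $K\le0$ on $\Int F$ which, near each boundary curve, has the form
\[
ds^2+u(s)^2d\theta^2\quad(0<s<s_0),\qquad u(s)=\delta s\ \text{ or }\ u(s)=\delta\kappa^{-1}\sinh\kappa s .
\]
Its completion has one \emph{tip} for each boundary curve. The metric is \emph{large} if these neighborhoods can be chosen disjoint, with $u(s_0)>3$. In that case, replacing $u$ by $\varphi\circ u$ gives a metric with $K\le0$ on $F$ which is a product near $\bord F$, with boundary curves of length $1$. We call it an \emph{opened} metric.

Likewise, we shall meet $3$-dimensional metrics whose completions have singular \emph{edges}, near which they have the form $g_B+a^2d\theta^2$. Here $(B,g_B)$ is a surface with geodesic boundary, and $a$ vanishes exactly on $\bord B$. Such a metric has $K\le0$ if and only if $g_B$ has $K\le0$ and $a$ is convex. We call it \emph{large} if $a>3$ on the frontiers of disjoint neighborhoods of this kind. Recall also that $dr^2+f(r)^2g$ has $K\le0$ whenever $f$ is convex and $g$ has $K\le0$.

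Slow interpolation inside a warped product is a familiar device, see for instance~\cite{fj}. The point of the next lemma is that it can be done with arbitrarily small final slope.

\begin{lem}\label{cone}
Let $g_0,g_1$ be cone metrics on $F$, with $g_0$ large, and let $\eta>0$. After changing $g_1$ by an isotopy, the following holds for all sufficiently large $\lambda$. There is a large metric with $K\le0$ on some $\Int F\times[0,R]$ which equals $dr^2+g_0$ for $r\le1$, and equals $dr^2+f(r)^2g_1$ near $r=R$, where $f$ is convex, $f(R)=\lambda$ and $0<f'(R)<\eta$.
\end{lem}

\begin{proof}
We first join $g_0$ to $g_1$ through metrics with $K\le0$. Near each tip, interpolate linearly between $u$ and a convex function which equals $\delta s$ near $0$ and $u$ near $s_0$. After this and an isotopy, the two metrics are flat and equal near the tips.

Let $\bar g_t=(1-t)g_0+tg_1$, and let $\omega_t$ be its curvature form. By Gauss--Bonnet, the integral of $\omega_t$ over each component of $F$ is constant. So on the closed surface we can solve
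\[
(\Delta_{\bar g_t}v_t)\,dA_{\bar g_t}=\omega_t-(1-t)\omega_0-t\omega_1
\]
smoothly in $t$, with $v_0=v_1=0$. The metric $e^{2v_t}\bar g_t$ has curvature form $(1-t)\omega_0+t\omega_1\le0$. Near each tip $v_t$ is harmonic, so this metric is a flat cone of angle $\delta$ there. After pulling back by an isotopy, the path is constant near the tips.

Altogether we have a smooth path $g_t$, $t\in[0,1]$, between the original metrics. Near the tips it has the form $ds^2+u_t(s)^2d\theta^2$. Rescaling $\theta$ identifies it locally with a smooth family of metrics on a disk, so the estimates below are uniform.

Let $\psi:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. For $1\le r\le e^T$ consider
\[
dr^2+f(r)^2g_{t(r)},\qquad f(r)=\sigma r^{1+b/T},\qquad t(r)=\psi(T^{-1}\log r),
\]
where $T\ge b\ge1$ and $\sigma>0$ are to be chosen. The shape operator of the slices is
\[
\mathsf A=(f'/f)\,\mathrm{Id}+\tfrac12t'g_t^{-1}\bord_tg_t .
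\]
We have $t'=O(1/Tr)$ and $t''=O(1/Tr^2)$. Hence
\[
\mathsf A'+\mathsf A^2=(f''/f)\,\mathrm{Id}+O(1/Tr^2),\qquad f''/f\ge b/Tr^2,
\]
with constants depending only on the path and on $\psi$. Fix $b$ so large that $\mathsf A'+\mathsf A^2\ge1/Tr^2$. Then fix $\sigma$ with $2\sigma e^b<\eta$, so that $f'<\eta$ for every $T$.

On planes containing $\bord_r$, the curvature operator is $-(\mathsf A'+\mathsf A^2)\le-1/Tr^2$. By the Gauss equation, its entry on the plane tangent to the slice is at most $-\det\mathsf A$, which is at most $-1/2r^2$ for large $T$. By the Codazzi equation, the remaining entries are $O(|t'|/f)=O(1/\sigma Tr^2)$. For large $T$ their squares are negligible compared with $(1/Tr^2)(1/2r^2)$. Hence $K<0$.

Multiply this metric by a large constant. This does not change $f'$, and it makes the metric large and $f>1$. Extend $f$ backwards as a convex function which is eventually equal to $1$. Extend it forwards as a convex function of slope less than $\eta$, until it reaches $\lambda$.
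\end{proof}

We need two more elementary operations. Near a geodesic boundary, a surface with $K\le0$ has Fermi coordinates $ds^2+h(s,y)^2dy^2$, with $h$ convex and nondecreasing in $s$. To \emph{flatten} it is to replace $h(s,y)$ by $h(\epsilon\varphi(s/\epsilon),y)$, for small $\epsilon$. This keeps $K\le0$ and makes the metric a product near the boundary. It changes nothing where the metric was flat.

Next, consider a toral cusp $dt^2+e^{-2t}g$, $t\ge0$, where $g$ has systole $\mu$. Call a flat metric $g'$ on the torus \emph{attainable} if, for every $\lambda\ge2/\mu$, the cusp scaled by $\lambda$ can be modified away from $t=0$ into a compact collar with $K\le0$ which ends as a product with $g'$. The following metrics are attainable, as in~\cite[\S2]{leeb}.
\begin{itemize}
\item Any multiple of $g$ in which some closed geodesic has length at most $1$. One replaces $e^{-t}$ by a convex function which is eventually constant.
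\item All sufficiently small multiples of the metrics in a given compact family. One first changes $g$ slowly along the cusp, keeping $K<0$.
\end{itemize}

\begin{prop}\label{metric}
Let $Z$ be the disjoint union of the acylindrical blocks of a stage. Suppose given opened metrics on its inner faces and attainable metrics on the tori of $P$. Then $Z$ has a complete metric with $K\le0$ such that:
\begin{enumerate}
\item[(i)] it is a product near $\Phi$ and near $P$, these meet at right angles, and the inner faces have product collars of width $1$;
\item[(ii)] it induces the given metrics, and opened metrics on the outer faces;
\item[(iii)] the components of $P$ other than tori are flat, of circumference $1$, and those coming from $\calA$ all have the same width.
\end{enumerate}
\end{prop}

\begin{proof}
Start with the metric of Proposition~\ref{hyp}. A cusp of rank one is $dt^2+e^{-2t}(\mu^2d\theta^2+dy^2)$, where $y$ runs over an interval. As in the Gromov--Thurston $2\pi$-theorem~\cite{bh}, replace it by
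\[
dt^2+a(t)^2d\theta^2+b(t)^2dy^2,\qquad 0\le t<2 .
\]
Here $a$ and $b$ are decreasing, have positive second derivatives, and are unchanged near $0$. Near $2$ they equal $\delta\sinh(2-t)$ and $\epsilon\cosh(2-t)$. Such functions exist for all $\epsilon<1$, because $\delta<\mu/2$. The new metric has $K<0$ and is hyperbolic near the edge $t=2$. The faces are still totally geodesic, and carry cone metrics. We choose the constants $\epsilon$ so that the edges coming from $\calA$ have the same length.

Near a face, write the metric as $dr^2+g_r$. Replace $g_r$ by $g_r+\zeta(r)(\cosh^2r\,g_0-g_r)$. Here the cutoff $\zeta$ equals $1$ near $0$, and both its support and $|r\zeta'|+|r^2\zeta''|$ are very small. Since $\cosh^2r\,g_0-g_r=O(r^2)$, the curvature tensor stays close to convex combinations of those of $dr^2+g_r$ and $dr^2+\cosh^2r\,g_0$ at $r=0$. So $K<0$ is preserved. Nothing changes near the edges, and the rotations and reflections in $\theta$ remain isometries for $t\ge1$.

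Each face now has a collar $dr^2+\cosh^2r\,g_0$, $0\le r\le r_0$, with the same $r_0$ for all faces. On the outer ones, replace $\cosh$ by one fixed convex function which is constant near $0$ and unchanged near $r_0$. Then scale everything by a large factor $\lambda\ge2/\mu$.

Along the inner faces, attach the metrics given by Lemma~\ref{cone} for $\eta=(\cosh r_0-1)/r_0$. They start from the large cone metrics underlying the given opened metrics. Since $f'(R)<\eta<\sinh r_0$, the function $\lambda\cosh(r/\lambda)$ on $[0,\lambda r_0]$ can be replaced by a convex function which continues $f$ smoothly and is unchanged near $\lambda r_0$. The resulting metric has $K\le0$, and it is large if $\lambda$ is.

We now open the edges: near each of them, replace $g_B+a^2d\theta^2$ by $g_B+\varphi(a)^2d\theta^2$. As $\varphi\circ a$ is convex, we still have $K\le0$. The completion is again diffeomorphic to $Z$, and the metrics on the faces are opened. Flatten $B$ in the region $a<1/2$. This has no effect near the faces, where $B$ is flat. It can be done uniformly along noncompact edges, where the metric is eventually independent of $y$. The edges coming from $\calA$ have isometric neighborhoods, so they give annuli of equal widths.

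Finally, modify the toral cusps to obtain the given attainable metrics.
\end{proof}

\section{All together now}

We begin with the Seifert pieces. All $2$-orbifolds below are connected and have only cone singularities.

\begin{lem}\label{base}
\begin{enumerate}
\item[(i)] Let $B$ be a compact $2$-orbifold with nonempty boundary. Suppose that each boundary component is a circle, or a polygon whose sides are alternately marked and unmarked, and that the double of $B$ along the unmarked sides has $\chi\le0$. Prescribe one length for all marked sides, and a length for each circle, these being equal if $B$ is an annulus bounded by two circles. Then $B$ has a right-angled metric with $K\le0$, which is a product near the boundary and realizes these lengths.
\item[(ii)] A noncompact $2$-orbifold has a complete metric with $K\le0$, which is a product near the boundary and gives prescribed lengths to the boundary circles.
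\end{enumerate}
\end{lem}

\begin{proof}
(i) If $\chi=0$, there is a suitable flat metric. If $\chi<0$, regard the unmarked sides as mirrors. There is then a hyperbolic metric with geodesic boundary of any prescribed lengths~\cite[\S13.3]{notes}. Flatten along the circles and the marked sides, with the same $\epsilon$. This multiplies their lengths by a common factor, which we correct by scaling. Then flatten along the unmarked sides.

(ii) For a plane with at most one cone point, a half-plane or a half-open annulus, use a flat metric. Otherwise, cut along the frontiers of an exhaustion by large compact connected suborbifolds without compact complementary components. Apply (i) to the pieces, giving length $1$ to all cutting arcs and circles. To ensure completeness, insert flat collars of width $1$ along the cuts.
\end{proof}

Let $\Sigma$ be a Seifert manifold over such a base. Give its boundary tori, other than those lying over polygons, flat metrics in which the fibers have a common length $\ell$. On each of them fix a positive homology basis $(\phi,\gamma)$, where $\phi$ is the fiber. Call $\langle\phi,\gamma\rangle/\ell^2$ the \emph{twist}.

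We want to extend these metrics in the form $\ell^2\alpha^2+g_B$. Here $g_B$ comes from Lemma~\ref{base}, and $\alpha$ is a closed $1$-form, twisted by the orientation of the fibers, with period $1$ on a regular fiber. Such a metric is locally a product, so it has $K\le0$. The twists prescribe the periods of $\alpha$ on the given tori. The obstruction to extending them lies in the twisted $H^2$ of $B$ relative to its boundary circles. Hence there is no obstruction if $B$ is noncompact or has a polygonal boundary component. We then call $\Sigma$ \emph{free}. Otherwise we call $\Sigma$ \emph{rigid}, and there is a single condition: the sum of the twists must equal a topological constant~\cite[\S2]{leeb}.

\begin{proof}[Proof of the Theorem]
Section~1 splits $M$ into the components of $V$ and the manifolds $Q$. We collapse each maximal finite chain of pieces $Q\cong T^2\times I$ to a torus, and regard an infinite chain as one free Seifert piece. We also merge rigid Seifert pieces whose fibers agree along a common torus. A noncompact union of these becomes free.

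Call a torus of $\bord V$ \emph{late} if it meets a face of a stage. Each side of any other splitting torus is a toral cusp, a free Seifert piece, or a rigid Seifert piece. Here blocks of type (a) count as free pieces, fibered so that their faces are vertical.

\medskip
\emph{Step 1: the tori which are not late.} Free pieces are given fiber length $1$. Call a rigid piece \emph{terminal} if it has a neighbor which is not rigid. We choose an \emph{exit} torus for each rigid piece. For a terminal piece, the exit leads to a nonrigid neighbor, and to a free one with the same fiber if there is one.

For the other pieces, consider the adjacency graph of all rigid pieces. It is locally finite. As $M$ is noncompact, each finite component contains a terminal vertex. Exhaust the graph by finite sets $\emptyset=D_0\subset D_1\subset\cdots$ such that each finite component of the complement of $D_n$ contains a terminal vertex. The exit of a nonterminal vertex of $D_{n+1}\setminus D_n$ is the first edge of a shortest path which avoids $D_n$ and reaches a terminal vertex or leaves $D_{n+1}$. The exits then form a forest, in which each piece has finitely many predecessors.

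Suppose for the moment that fiber lengths $\ell_\Sigma$ have been chosen. On a torus which is not an exit, we choose the flat metric as follows.
\begin{itemize}
\item Between Seifert pieces with different fibers, we make the fibers orthogonal.
\item Between Seifert pieces with the same fiber, we fix any metric of fiber length $1$.
\item Between a Seifert piece and a cusp, we take the multiple of the cusp metric which has the right fiber length.
\item Between two cusps, we take a metric attainable from both.
\end{itemize}

By induction along the forest, the twist on the exit of each rigid piece $\Sigma$ is now determined. On a torus carrying two different fibers $\phi,\phi'$, the twist seen from $\Sigma$ is a nonconstant affine function of $\langle\phi,\phi'\rangle/\ell_\Sigma^2$. Assume inductively that $|\langle\phi,\phi'\rangle|\le\ell_\Sigma^2$ on all exits leading into $\Sigma$. Then the twist on the exit of $\Sigma$ is bounded independently of the fiber lengths. There are three cases.
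\begin{itemize}
\item The exit leads to a Seifert piece $\Sigma'$ with a different fiber. The twist prescribes $\langle\phi,\phi'\rangle$, with $|\langle\phi,\phi'\rangle|\le C_\Sigma\ell_\Sigma^2$ for a constant $C_\Sigma\ge1$. If $\ell_{\Sigma'}>C_\Sigma\ell_\Sigma$, this defines a flat metric, and the inductive bound holds.
\item The exit leads to a cusp. If $\ell_\Sigma\le1$ is small enough, an attainable metric has this fiber length and twist.
\item The exit leads to a free piece with the same fiber. We set $\ell_\Sigma=1$, and any twist is allowed.
\end{itemize}
These conditions bound ratios of lengths along the edges of a forest, and constrain only the roots further. So they can all be satisfied. Terminal pieces have $\ell_\Sigma\le1$, so all the metrics chosen on cusps are attainable. We obtain metrics with $K\le0$ on all compact pieces.

\medskip
\emph{Step 2: the noncompact manifolds $Q$.} We proceed stage by stage. Assume that the inner faces of a stage $X$ carry opened metrics. Apply Proposition~\ref{metric} to its acylindrical blocks. Let $w$ be the common width in (iii), or $1$ if there is no such annulus. Give each block $\Pi\times I$ a product metric. If it has an inner face, use the metric of that face and width $1$. Otherwise use any opened metric and width $w$.

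For a block of type (a), mark the sides of the base which correspond to $\calA$. The base is not a nonsingular bigon, since no member of $\calA$ is parallel into a face. So Lemma~\ref{base}(i) applies, with marked sides of length $w$, and we take fiber length $1$.

Glue the blocks by isometries in the given isotopy classes. This gives a complete metric with $K\le0$ on $X$. It is a product near the boundary and induces opened metrics on the outer faces, so the induction can continue. The resulting metric on $Q$ is smooth. It is complete, because a path crosses a collar of width $1$ each time it passes to the next stage. The open annuli of $\bord Q$ are isometric to $\Rr/\Zz\times\Rr$, and the late tori receive flat metrics of fiber length $1$.

\medskip
\emph{Step 3: the noncompact Seifert pieces.} All their boundary tori now carry flat metrics of fiber length $1$. Since these pieces are free, Lemma~\ref{base}(ii) extends them to complete metrics with $K\le0$. The open annuli in their boundaries are again isometric to $\Rr/\Zz\times\Rr$.

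Every gluing map is now isotopic to an isometry, and every piece is complete and is a product near its boundary. We glue the pieces, inserting a product collar of width $1$ along each torus and each open annulus. The result is a complete smooth metric with $K\le0$ on $M$.
\end{proof}

\emph{Remarks.}
\begin{itemize}
\item End-irreducibility cannot simply be dropped, even for manifolds covered by $\Rr^3$. The fake open solid torus of Scott and Tucker has no complete metric with $K\le0$~\cite[Example~2.7]{bel}. We do not determine which of the remaining irreducible open manifolds have one.
\item For graph manifolds, noncompactness enters through the choice of exits, which sends the obstruction of each rigid piece to a more flexible piece or to infinity. This is why Leeb's closed counterexamples have no open analog.
\end{itemize}

\begin{thebibliography}{99}
\small
\bibitem{bel} I.~Belegradek. Topology of open nonpositively curved manifolds. arXiv:1306.1256.
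\bibitem{bh} S.~Bleiler and C.~Hodgson. Spherical space forms and Dehn filling. \emph{Topology} 35 (1996).
\bibitem{bbcm} J.~Brock, K.~Bromberg, R.~Canary and Y.~Minsky. Windows, cores and skinning maps. arXiv:1601.05482.
\bibitem{bmns} J.~Brock, Y.~Minsky, H.~Namazi and J.~Souto. Bounded combinatorics and uniform models for hyperbolic 3-manifolds. \emph{J. Topol.} 9 (2016).
\bibitem{bk} S.~Buyalo and V.~Kobel'skii. Geometrization of infinite graph-manifolds. \emph{Algebra i Analiz} 8 (1996).
\bibitem{cm} R.~Canary and D.~McCullough. Homotopy equivalences of 3-manifolds and deformation theory of Kleinian groups. \emph{Mem. Amer. Math. Soc.} 172 (2004).
\bibitem{cmin} R.~Canary and Y.~Minsky. On limits of tame hyperbolic 3-manifolds. \emph{J. Differential Geom.} 43 (1996).
\bibitem{cre} T.~Cremaschi. Hyperbolization of infinite-type 3-manifolds. arXiv:1904.11359.
\bibitem{cre2} T.~Cremaschi. A locally hyperbolic 3-manifold that is not homotopy equivalent to any hyperbolic 3-manifold. \emph{Conform. Geom. Dyn.} 24 (2020).
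\bibitem{fj} F.~T. Farrell and L.~Jones. Negatively curved manifolds with exotic smooth structures. \emph{J. Amer. Math. Soc.} 2 (1989).
\bibitem{fhs} M.~Freedman, J.~Hass and P.~Scott. Least area incompressible surfaces in 3-manifolds. \emph{Invent. Math.} 71 (1983).
\bibitem{jaco} W.~Jaco. \emph{Lectures on three-manifold topology}. Amer. Math. Soc., 1980.
\bibitem{js} W.~Jaco and P.~Shalen. Seifert fibered spaces in 3-manifolds. \emph{Mem. Amer. Math. Soc.} 21 (1979).
\bibitem{joh} K.~Johannson. \emph{Homotopy equivalences of 3-manifolds with boundaries}. Lecture Notes in Math. 761, Springer, 1979.
\bibitem{kap} M.~Kapovich. \emph{Hyperbolic manifolds and discrete groups}. Birkh\"auser, 2001.
\bibitem{leeb} B.~Leeb. 3-manifolds with(out) metrics of nonpositive curvature. \emph{Invent. Math.} 122 (1995).
\bibitem{mai} S.~Maillot. Some open 3-manifolds and 3-orbifolds without locally finite canonical decompositions. \emph{Algebr. Geom. Topol.} 8 (2008).
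\bibitem{mcc} D.~McCullough. Compact submanifolds of 3-manifolds with boundary. \emph{Quart. J. Math. Oxford} 37 (1986).
\bibitem{ohs} K.~Ohshika. Thurston's broken windows only theorem revisited. arXiv:2306.10254.
\bibitem{ss} J.~Souto and M.~Stover. A Cantor set with hyperbolic complement. \emph{Conform. Geom. Dyn.} 17 (2013).
\bibitem{notes} W.~Thurston. \emph{The geometry and topology of three-manifolds}. Princeton lecture notes.
\bibitem{th3} W.~Thurston. Hyperbolic structures on 3-manifolds, III. arXiv:math/9801058.
\bibitem{wal} F.~Waldhausen. On irreducible 3-manifolds which are sufficiently large. \emph{Ann. of Math.} 87 (1968).
\end{thebibliography}

\end{document}
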